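\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\ot{\otimes}\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\def\Z{\mathbb Z}\def\F{\mathbb F}\def\E{\mathbb E}\def\1{\mathbf 1}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cG{\mathcal G}
\def\cL{\mathcal L}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vc}{Vec}\DeclareMathOperator{\im}{im}

\begin{document}
\title{Pointed finite tensor categories over non-solvable groups}
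\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite non-solvable group and every associator, we determine the finite-dimensional Nichols algebras supported on a generating conjugacy class. After a central extension that trivializes the associator, they are the Fomin--Kirillov algebra of $S_5$ and its twist. In particular, every pointed finite tensor category over a non-abelian simple group is semisimple. The main tool is a restriction on Hodge numbers of Hurwitz curves, obtained by letting the absolute Galois group act on the Drinfeld double.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\Bbbk=\mathbb C$. The invertible objects of a pointed finite tensor category $\cC$ span a category $\Vc_G^\omega$. Extensions between them form a Yetter--Drinfeld module $V\in\cZ(\Vc_G^\omega)$, whose Nichols algebra $\cB(V)$ is finite-dimensional \cite{AP}. So the classification of these categories requires knowing all such $V$.

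For abelian $G$ and trivializable $\omega$, Angiono and Galindo \cite{AG} reduced the problem to ordinary Hopf algebras by de-equivariantization. Huang, Liu, Yang and Ye \cite{HLYY} treated all associators on abelian groups. For $\omega=1$, Heckenberger and Vendramin \cite{HV} settled the non-simple modules over non-abelian groups, and Li \cite{Li} studies rank two with an associator. Still for $\omega=1$, simple modules over solvable groups were classified in \cite{AHV}, where the non-solvable case is left open, and the transpositions of $S_6$ were excluded in \cite{A+}. We solve the non-solvable case for all associators.

\begin{theorem}\label{main}
Let $G$ be a finite non-solvable group and $\omega\in Z^3(G,\Bbbk^\times)$. Let $V\in\cZ(\Vc_G^\omega)$ be supported on a conjugacy class $X$ that generates $G$. Then $\dim\cB(V)<\infty$ if and only if the following hold:
\begin{enumerate}
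\item $G/Z(G)\simeq S_5$, and $X$ maps bijectively onto the transpositions;
\item $X$ lifts to a class of a finite central extension of $G$ on which $\omega$ is trivial, and there $V$ becomes one of the two ordinary Yetter--Drinfeld modules with $\dim V_x=1$ and $x$ acting on $V_x$ by $-1$.
\end{enumerate}
\end{theorem}

These two Nichols algebras are known to have dimension $8294400$, see \cite{A+}. So only the necessity has to be proved.

\begin{coro}\label{cor}
Let $\cC$ be a pointed finite tensor category with group $G$. If the elements $g$ with $\Ext^1(g,\1)\ne0$ generate a non-solvable group, then $G$ has a subnormal subgroup $K$ with $K/Z(K)\simeq S_5$. If $G$ is a non-abelian simple group, then $\cC\simeq\Vc_G^\omega$.
\end{coro}

Arguments with subracks do not reach classes in which any two non-commuting elements generate the group. Our criterion, Theorem \ref{hodge}, does. Singular vectors of degree two in Verma modules map onto the first cohomology of certain curves. We show that if $\dim\cB(V)<\infty$, then each isotypic part of this cohomology has a single Hodge type.

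The link between Nichols algebras and Hurwitz spaces is due to Ellenberg, Tran and Westerland \cite{ETW} and to Kapranov and Schechtman \cite{KS}. The Galois action on braided categories is Drinfeld's \cite{Dr}, and we transport it to the double by a construction of \v Severa \cite{Se}. The last section uses consequences of the classification of finite simple groups. We do not classify the modules over solvable groups, nor the liftings.

Section \ref{s2} fixes the setting. Section \ref{s3} proves the criterion, and Section \ref{s4} turns it into group theory. Section \ref{s5} contains the proof of Theorem \ref{main}.

\subsection*{Notation}
We write $y^x=x^{-1}yx$, and $\mu_n$ for the $n$-th roots of unity. The \emph{angle} of $e^{2\pi i\vartheta}$, $0\le\vartheta<1$, is $\vartheta$. For a unitary operator $u$, $a(u)$ is the mean of the angles of its eigenvalues. Associativity constraints are suppressed.

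\section{Preliminaries}\label{s2}

\subsection{Twisted Yetter--Drinfeld modules}
Put $\cY=\cZ(\Vc_G^\omega)$. A simple object is given by a conjugacy class and an irreducible projective representation of a centralizer. The objects supported at $1$ are the representations of $G$. The braiding $c$ sends $V_x\ot W_y$ to $W_{xyx^{-1}}\ot V_x$. We let $\omega$ take values in roots of unity. Braid groups then act through finite groups, since they act monomially on the regular module.

Finite dimensionality of $\cB(V)$ is preserved by Galois conjugation. It is also preserved by passing to a subgroup $K$ and a subobject of $\bigoplus_{x\in K}V_x$.

If $V=V_1\oplus\dots\oplus V_s$ with $V_i$ simple, we may replace $G$ by $G\times(\Z/N)^s$ and put $V_i$ in degree $e_i$. So we may assume that $G$ has a character taking any prescribed root of unity $z_i$ on $\supp V_i$. We do this without comment.

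\begin{definition}
A subset or element of a finite group $\Gamma$ is \emph{admissible} if it lies in the image of $\supp V$ under an epimorphism $G\to\Gamma$, for some $(G,\omega,V)$ with $\dim\cB(V)<\infty$.
\end{definition}

Admissibility passes to subgroups and quotients.

\subsection{Verma modules}
Let $R=\cB(V)$ be finite-dimensional, and let $\cZ$ be the category of Yetter--Drinfeld $R$-modules in $\cY$, see \cite{HS}. It is a non-degenerate braided finite tensor category \cite{Sh1}. It is pivotal: the double dual rescales the action of each $V_i$ by a root of unity, which can be absorbed into the pivotal structure of $\cY$ by a character of $G$. Hence $\cZ$ has a twist $\theta$.

Let $\partial:X\to V\ot X$ be the degree one part of the coaction. For $\lambda\in\cY$ simple, the Verma module $M(\lambda)=R\ot\lambda$ satisfies $\Hom_\cZ(M(\lambda),X)=\Hom_\cY(\lambda,\ker\partial)$. Let $L(\lambda)$ be its simple graded quotient. On $W=V\ot V\ot\lambda$ put
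\[
\sigma=-c_{V,V}\ot\id,\qquad\tau=\id\ot c_{\lambda,V}c_{V,\lambda}.
\]
The Yetter--Drinfeld condition gives $\partial=1-c^2$ on $M(\lambda)_1$, and
\begin{equation}\label{partial}
\partial[w]=(1+\sigma\tau)(1-\sigma)w\qquad\text{for }[w]\in M(\lambda)_2=W/\ker(1-\sigma).
\end{equation}
Thus $L(\lambda)_1\simeq\im(1-c^2)$ and $L(\lambda)_2\simeq\im\,(1-\tau)(1+\sigma\tau)(1-\sigma)$.

\begin{lemma}\label{ray}
If $\cB=\cB(V\oplus\lambda)$ is finite-dimensional, so is $\cB(L(\lambda)_k)$.
\end{lemma}
\begin{proof}
We use the standard subquotient of \cite[\S3]{AAH}, which makes sense in $\cY$. Give $V$ weight $1$ and $\lambda$ weight $-k$. Let $K=\Delta^{-1}(\cB_{\ge0}\ot\cB)$. Then $K/K_{>0}$ is a Hopf algebra containing $(\operatorname{ad}V)^k\lambda\simeq L(\lambda)_k$ among its primitive elements.
\end{proof}

\subsection{Parabolic cohomology}
Consider a local system of rank $d$ with finite monodromy on a punctured curve of genus $\mathsf g$, with local monodromies $u_i$. Let $h^0$ be the dimension of its invariants. By the Chevalley--Weil formula, the two Hodge numbers of its parabolic cohomology $H^1_{\rm par}$ are
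\begin{equation}\label{CW}
h^\pm=d\Big(\mathsf g-1+\sum_ia(u_i^{\pm1})\Big)+h^0.
\end{equation}
We call the local system \emph{definite} if $h^+h^-=0$. Summands of definite systems are definite.

A representation of $\Pi=\la\sigma,\tau\mid(\sigma\tau)^2\ra$ is viewed as a local system on $\mathbb P^1$ with monodromies $\sigma,\tau,(\sigma\tau)^{-1}$. The subgroup $F_2=\la\sigma^2,\tau\ra$ is free of index two.

\section{The Galois action on the double}\label{s3}

Let $V=V_1\oplus\dots\oplus V_s$ with $V_i$ simple and $\dim\cB(V)<\infty$.

\begin{theorem}\label{hodge}
Let $\lambda,\mu\in\cY$ be simple, fix $i,j$, and put
\[
W_{\lambda\mu}=\Hom_\cY\big(\mu,(V_i\ot V_j+V_j\ot V_i)\ot\lambda\big).
\]
If $(\sigma\tau)^2$, which acts by a scalar, is $1$ on $W_{\lambda\mu}$, then $W_{\lambda\mu}$ is definite.
\end{theorem}

\subsection{Automorphisms that rescale the monodromy}
The forgetful functor identifies $\cZ$ with the modules over a finite-dimensional $\Z^s$-graded algebra $A\supset D^\omega(G)$. The tensor product comes from an algebra map $\Delta:A\to A\ot A$. The double braiding is an element $M\in A\ot A$ with $\Delta\theta=(\theta\ot\theta)M$. Let $M=M_sM_u$ be its Jordan decomposition. The factor $M_s$ has finite order, because $\theta$ acts on each $L(\lambda)$ by a root of unity.

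Let $\cG$ be the algebraic group of triples $(\alpha,J,\nu)$ such that
\[
(\alpha\ot\alpha)\Delta(b)=J\Delta(\alpha b)J^{-1},\qquad(\alpha\ot\alpha)M=JM_sM_u^\nu J^{-1}.
\]
Here $\alpha$ is a graded automorphism of $A$ fixing $D^\omega(G)$ pointwise, $J\in A\ot A$ is a unit of degree zero, and $\nu\in\Bbbk^\times$. No compatibility with the associator is required. The grading torus is central in $\cG$. Let $\delta_1,\dots,\delta_s$ be the corresponding derivations.

\begin{prop}\label{ham}
Let $\xi,\eta\in\operatorname{Lie}\cG$ commute, with $d\nu(\xi)=0\ne d\nu(\eta)$. Then the derivation $\xi$ is a linear combination of the $\delta_i$ and an inner derivation.
\end{prop}

The model is the fact that a symplectic vector field commuting with a Liouville field is Hamiltonian.

\begin{proof}
We recall some standard facts \cite{KL,Sh1,Sh2}. Write $H^n(X)=\Ext^n_\cZ(\1,X)$. Then $H^1(\1)=0$ by \cite[Theorem 4.4.1]{EGNO}.

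An $A$-bimodule $P$ gives an object $P_{\rm ad}\in\cZ$ with $HH^*(A,P)=H^*(P_{\rm ad})$, compatibly with products. The end $\cL=A_{\rm ad}$ is a Hopf algebra in $\cZ$ with a two-sided integral $\Lambda:\cL\to\1$. The coend $C=(A^*)_{\rm ad}$ is its dual, with unit $\eps$, and $\la fb,b'\ra=\la f,bb'\ra$.

Let $P\boxtimes P'$ be $P\ot P'$ with both actions through $\Delta$. The braiding gives $(P\boxtimes P')_{\rm ad}\simeq P_{\rm ad}\ot P'_{\rm ad}$. Under this isomorphism $\Delta$ becomes the coproduct of $\cL$, and $M$ becomes a morphism $\1\to\cL\ot\cL$. Contraction with its first leg is an isomorphism $D:C\to\cL$. Up to a power of the antipode, $D$ is Drinfeld's isomorphism of Hopf algebras. So on cohomology it respects products and primitive classes.

The classes in $H^1(\cL)$ of elements of $\operatorname{Lie}\cG$ are primitive, by the first equation defining $\cG$.

\emph{Step 1.} Let $\zeta\in H^1(\cL)$ be primitive and $\beta_\zeta=D^{-1}\zeta$. Transposing the primitivity of $\beta_\zeta$ gives $\beta_\zeta b=\eps(b)\beta_\zeta+\la\beta_\zeta,b\ra\eps$, as an identity in $\Ext^1(\cL,C)$ with variable $b$. Therefore
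\begin{equation}\label{beta}
\beta_\zeta\,H^1(\cL)\subset H^2(\1)\,\eps,\qquad(\beta_\zeta\boxtimes1)M=\beta_\zeta\boxtimes1+\eps\boxtimes\zeta.
\end{equation}
The second relation determines $\beta_\zeta$, as one sees by applying the counit of $C$.

Let $(\alpha,J,\nu)\in\cG$. Transport that relation by $p\mapsto J^{-1}(\alpha\ot\alpha)(p)J$. We get the same relation for $\alpha\beta_\zeta$ and $\alpha\zeta$, with $M_sM_u^\nu$ in place of $M$. As $M$ fixes $\eps\boxtimes\alpha\zeta$, it follows that
\begin{equation}\label{equiv}
\alpha\beta_\zeta=\nu^{-1}\beta_{\alpha\zeta}.
\end{equation}

\emph{Step 2.} Let $\varphi=D^{-1}(\log\theta_u)\in H^0(C)$, a trace on $A$ of degree zero. We claim that $\beta_\zeta=\varphi\zeta$.

Since $\zeta$ is primitive, $d(z)=D(D^{-1}(z)\zeta)$ is a derivation from $Z(A)$ to $H^1(\cL)$. The integral property gives $D(\Lambda\theta)=\Lambda(\theta)\theta^{-1}$, so $\Lambda(\theta)\ne0$. Next,
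\[
(\theta\zeta\ot1)M=(1\ot\theta^{-1})\Delta(\theta\zeta)-(1\ot\zeta)(\theta\ot1)M.
\]
Apply $\Lambda\ot\id$ and use $\Lambda(\theta\zeta)\in H^1(\1)=0$. We obtain $d(\theta^{-1})=-\theta^{-1}\zeta$. Hence $d(\log\theta_u)=\zeta$, as claimed.

\emph{Step 3.} For a trace $f$ and a derivation $\zeta$, the class $f\zeta$ is represented by $(b_0,b_1)\mapsto f(b_0\zeta(b_1))$. Connes' operator $B$ sends $\varphi\xi\eta$ to the cocycle $\varphi(\xi(b_0)\eta(b_1))-\varphi(\xi(b_1)\eta(b_0))$. By the Leibniz rule,
\[
B(\varphi\xi\eta)=(\varphi\circ\xi)\eta-(\varphi\circ\eta)\xi-\varphi[\xi,\eta].
\]
Differentiating \eqref{equiv} gives $(\varphi\circ\eta)\zeta=d\nu(\eta)\beta_\zeta$, and likewise for $\xi$. Thus $B(\beta_\xi\eta)=-d\nu(\eta)\beta_\xi$. By \eqref{beta}, the class of $\xi$ lies in $DB(H^2(\1)_0\,\eps)$, where the subscript denotes degree zero. The same holds for each $\delta_i$.

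\emph{Step 4.} It remains to show that $\dim H^2(\1)_0\le s$ and that the $\delta_i$ are independent in $H^1(\cL)$.

Let $Q=M(\1)$, with augmentation ideal $Q^+$, and let $N(\mu)$ be the coinduced module. Then $\Ext^*(X,N(\mu))=\Hom_\cY(\Tor^R_*(\1,X),\mu)$, and dually for Verma modules. Comparing degrees gives
\[
H^2(\1)_0=\Ext^1(Q^+,\1)_0=\Hom(Q^+,N(\1)/\1)_0\subset\textstyle\bigoplus_i\operatorname{End}(V_i).
\]

If $\sum a_i\delta_i$ is inner, it acts by a scalar on each $\Ext^*(\1,N(\mu))$. So it has finitely many eigenvalues on $\Tor^R_*(\1,\1)$. This space contains $\Tor^{\cB(V_i)}_*(\1,\1)$, which lives in infinitely many degrees. Hence all $a_i=0$.
\end{proof}

\subsection{Galois elements}
The category $\cZ$ is defined over a number field. Choose a prime $\ell$ at which its associator and braiding are integral, and identify $\Bbbk$ with $\overline{\mathbb Q}_\ell$. Profinite braid groups then act on tensor products in $\cZ$.

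An element $\gamma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on $\widehat F_2=\pi_1(\mathbb P^1\setminus\{0,1,\infty\})$ by $\mathbf x\mapsto\mathbf x^\kappa$, $\mathbf y\mapsto f^{-1}\mathbf y^\kappa f$, where $\kappa$ is the cyclotomic character. The pair $(\kappa,f)$ defines a new braiding and associator on $\cZ$ \cite{Dr,Ih}. Call the result $\cZ^\gamma$. If $\mathbf x,\mathbf y$ act on a triple product in $\cZ$ by the two adjacent double braidings, then the corresponding action in $\cZ^\gamma$ is the composite with $\gamma$.

\begin{prop}\label{galois}
Every $\gamma$ in a suitable open subgroup gives an element $(\alpha,J,\kappa_\ell(\gamma))$ of $\cG$ such that $(\alpha^*,J):\cZ^\gamma\to\cZ$ is a braided tensor functor. Moreover $\alpha(v)1=v$ in $Q$ for $v\in V$, and $J$ is the identity on the product of the lowest components of two graded modules.
\end{prop}
\begin{proof}
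The object $Q$ is a cocommutative coalgebra in $\cZ$, and $F(X)=X/VX$ is a braided colax monoidal functor $\cZ\to\cY$. It is \emph{adapted} to $Q$: $F(Q)=\1$, and the maps $F(X\ot Q\ot Y)\to F(X\ot Q)\ot F(Q\ot Y)$ are invertible.

For any such data, \cite[Theorem 1, Remark 5]{Se} makes $F(Q\ot Q)$ a Hopf algebra, and $X\mapsto F(Q\ot X)$ a braided tensor functor to its Yetter--Drinfeld modules. Identify $X$ with $F(Q\ot X)$ by $x\mapsto[1\ot x]$. The construction then returns $R$ and the identity functor.

For $\gamma$ near $1$ we have $\cY^\gamma=\cY$, since braid groups act on $\cY$ through finite groups. The iterated coproducts of $Q$ are braid invariant, and the colax structure of $F$ intertwines the braid actions. So $Q$ and $F$ keep their structures in $\cZ^\gamma$. By exactness, adaptedness need only be checked for $X=Y=A$, and it holds near $1$ by continuity.

We obtain a graded Hopf algebra in $\cY$ with the same underlying object as $R$. It has $\cB(V)$ as a subquotient, so it equals $\cB(V)$. The resulting functor $\cZ^\gamma\to\cZ$ is the identity on underlying graded objects of $\cY$. So it is restriction along a graded endomorphism $\alpha$ of $A$, which is invertible for $\gamma$ near $1$. Its tensor structure is $J$, and $M^\kappa=M_sM_u^{\kappa_\ell}$ near $1$.

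The last assertions hold because $F(Q\ot Q)$ acts on itself by multiplication, and because $F(Q\ot X)\to F(X)$ is compatible with the colax structures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
Let $U$ be the multiplicity space of $\mu$ in the part of $\ker\partial\subset M(\lambda)$ of degree $e_i+e_j$. The group $\cG$ acts on $M(\lambda)$, on $L=L(\lambda)$ and on $Q$ by $g(bv)=\alpha(b)v$, for $v$ of lowest degree. Thus it acts on $U$.

The $\delta_i$ and the inner derivations in $\operatorname{Lie}\cG$ act on $U$ by scalars. By Proposition \ref{galois}, $\nu$ is non-trivial on a maximal torus. By Proposition \ref{ham}, the identity component of its kernel in this torus acts on $U$ by scalars. So there is $N$ such that every ratio $r$ of two eigenvalues of any $g\in\cG$ on $U$ satisfies
\begin{equation}\label{ratio}
r^N\in\nu(g)^{\Z}.
\end{equation}

Let $j_k:M(\lambda)\to Q^{\ot k}\ot L$ be the morphism $v\mapsto1\ot\dots\ot1\ot v$, $v\in\lambda$. Its image is fixed by the braidings of the factors $Q$, and by the double braiding with $L$. Let $[w]\in M(\lambda)_2$ be singular, and put $w_1=(1-\sigma)w$. As $[w]$ vanishes in $L$, the vector $p=j_1[w]$ lies in $Q^+\ot L$. The counit of the middle factor gives an exact sequence of $\widehat F_2$-modules
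\[
0\to W\to(Q^+\ot Q\ot L)_2\to(Q^+\ot L)_2\to0.
\]
The action on the quotient is trivial, and $\mathbf x,\mathbf y$ act on $W$ as $\sigma^2,\tau$. The boundary of $p$ defines a map $U\to H^1(\widehat F_2,W_{\lambda\mu})$.

Let $g$ come from $\gamma$, and extend it to tensor products by $J^{-1}(g\ot g)$. It commutes with $j_1$ and with the counit, and it is the identity on $W$. Also $gb=\gamma(b)g$ for $b\in\widehat F_2$. So our map intertwines $g$ with the Galois action of $\gamma$.

We compute its image. Write $j_2[w]=p_{13}+p_{23}+w_1$, where subscripts give the positions of $p$. The braiding of the first two factors fixes this sum and sends $p_{23}$ to $p_{13}$. The element $\mathbf y$ fixes both the sum and $p_{23}$. Hence the lift $\tilde p=p_{13}+w_1$ satisfies
\[
\mathbf x\tilde p=\tilde p-(1+\sigma)w_1,\qquad\mathbf y\tilde p=\tilde p.
\]
By \eqref{partial}, $w_1$ runs through $\im(1-\sigma)\cap\ker(1+\sigma\tau)$. These are exactly the values at $\sigma$ of the parabolic cocycles of $\Pi$ that vanish at $\tau$. So the image of $U$ is $H=H^1_{\rm par}(\Pi,W_{\lambda\mu})$, embedded by restriction.

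The space $H$ is cut out by automorphisms from copies of $H^1$ of a projective curve. By Weil's theorem its Frobenius eigenvalues have equal absolute values. So \eqref{ratio} gives $r^N=1$ on $H$ for Frobenius elements, and by Chebotarev's theorem on our whole open subgroup. A smaller open subgroup therefore acts unipotently on $\operatorname{End}(H)$, and $H$ has a single Hodge--Tate weight. At a suitable place above $\ell$, the multiplicities of the two weights are $h^+$ and $h^-$ \cite{Ta}.
\end{proof}

\section{Admissible conjugacy classes}\label{s4}

\subsection{Pairs}
Let $\dim\cB(V)<\infty$ and $x,y\in\supp V$. Put $K=\la x,y\ra$ and $g=xy$, and restrict $V$ to $K$. Choose simple summands whose supports contain $x$ and $y$. The operator $\sigma$ moves $(x,y)$ to $\sigma(x,y)=(xyx^{-1},x)$, and $\sigma^2$ conjugates the pair by $g$. Let $m_0$ be the period of $(x,y)$ under $\sigma$, and $k_0$ the order of $g$ modulo $Z(K)$.

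\begin{lemma}\label{local}
Let $\chi$ be an irreducible representation of $K$.
\begin{enumerate}
\item[(A)] Suppose that the two summands are different. For all $\eta$ in some coset of $\mu_{k_0}$, and all roots of unity with $z_1z_2\eta=1$, the local system with monodromies $\eta\chi(g)^{-1}$, $z_2\chi(y)$, $z_1\chi(x^y)$ is definite. If the summands coincide but $\sigma(x,y)$ is not conjugate to $(x,y)$, this holds with $z_1=z_2$.
\item[(B)] Suppose that $\chi$ factors through a centerless quotient in which an element $t$ conjugates $(x,y)$ to $\sigma(x,y)$. For all $\eta$ in some coset of $\mu_{m_0}$ and $z=\pm\eta^{-1}$, the representation $\sigma\mapsto\eta\chi(t)^{-1}$, $\tau\mapsto z\chi(y)$ of $\Pi$ is definite.
\end{enumerate}
The same cosets serve for all $\chi$ trivial on $Z(K)$.
\end{lemma}
\begin{proof}
Let $\lambda$ be $\chi$ twisted by the character with values $z_i$. Then $\tau$ acts on $V_{x'}\ot V_{y'}\ot\lambda$ by $\lambda(y')$.

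For (B), let $v\in V_x\ot V_y$ be any eigenvector of $\sigma^{m_0}$, with eigenvalue $\eta^{m_0}$. The map
\begin{equation}\label{embed}
u\mapsto\sum_{0\le j<m_0}\eta^{-j}\sigma^jv\ot\chi(t)^ju
\end{equation}
embeds the stated representation in $W$. Since $t^2=g$ and $tyt^{-1}=x$, we have $(t^{-1}y)^2=1$. The representation is irreducible, so it occurs in some $W_{\lambda\mu}$.

For (A), use $\sigma^2$ and $g$ in place of $\sigma$ and $t$. This gives an irreducible representation of $F_2$ inside a subobject $W'\subset W$ with $W'\cap\sigma W'=0$. So the induced representation of $\Pi$ occurs in some $W_{\lambda\mu}$, and it has the same parabolic cohomology.
\end{proof}

For $\omega=1$ the next lemma follows from \cite{HV}.

\begin{lemma}\label{nonconj}
If the two summands are different, in particular if $x,y$ are not conjugate in $K$, then $(xy)^2=(yx)^2$ and $K$ has an abelian subgroup of index at most two. Hence $x^2$ commutes with $y^2$. Also, after exchanging $x$ and $y$ if necessary, $y$ commutes with $x^2$ and with $y^x$.
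\end{lemma}
\begin{proof}
Let $\chi$ have degree $d\ge2$. Fix $\eta$ as in (A), and let $r>0$ be the rank of $1-\eta\chi(g)^{-1}$.

For generic $z_1$, \eqref{CW} gives $h^++h^-=r$, so $h^+\in\{0,r\}$. The mean of $h^+$ over $z_1$ is $d\,a(\eta\chi(g)^{-1})$, strictly between $0$ and $r$. So $h^+$ has jumps by $-r$ and by $r$. Therefore both $\chi(x)$ and $\chi(y)$ have an eigenspace of dimension at least $r$.

By irreducibility these dimensions equal $r$, and $2r\le d$. Thus each of the $k_0$ values $\eta$ is an eigenvalue of $\chi(g)$ of multiplicity at least $d/2$. So $k_0=2$ and $r=d/2$.

Scott's inequality \cite{Sc} says that the dimensions of the centralizers of the three monodromies add up to at most $d^2+2$. Hence $d^2/2+2(d^2/4+d/2)\le d^2+2$, and $d=2$. A two-generated group with all degrees at most two has an abelian subgroup of index at most two, by \cite[Theorem 12.11]{Is}.
\end{proof}

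\begin{lemma}\label{small}
\begin{enumerate}
\item If $K$ maps onto $A_4$ or $S_4$, with $x,y$ going to conjugate $3$-cycles or $4$-cycles, then $xyx=yxy$, and $\sigma^3=1$ on $V_x\ot V_y$.
\item Suppose that $K$ maps onto $\F_q\rtimes\la b\ra$, with $x,y$ going to conjugates of $b\in\F_q^\times$, of order $n=2^j\ge4$. Then $n=4$ and $(xy)^2=(yx)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use (B) with $z=\eta^{-1}$.

In (1), $t$ has order $3$. Let $\chi$ be the rotation representation. If $\eta$ has angle $\vartheta\in(\frac13,\frac23)$, the angles of the three monodromies add up to $3\vartheta$, $3-3\vartheta$ and $1$, so $h^\pm=1$. The coset of $\mu_{m_0}$ must avoid this arc, so it is $\mu_3$.

In (2), $t$ has multiplier $-b$. An irreducible $\chi$ of degree $n$ is free over $\la t\ra$, $\la y\ra$ and $\la t^{-1}y\ra$. So $h^\pm=n/4$ if $\eta^n\ne1$, and $h^\pm=n/4-1$ otherwise. Hence $n=4=m_0$.
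\end{proof}

\begin{prop}\label{solv}
Any two elements of an admissible set generate a solvable group.
\end{prop}
\begin{proof}
Take a counterexample $\Gamma=\la x,y\ra$ of least order. It has a unique minimal normal subgroup, which is non-abelian. By Lemma \ref{nonconj}, $x$ and $y$ are conjugate, of order $n\ge3$. If an element $t$ as in (B) exists in $\Gamma$, we use (B) and let $m$ be its order. Otherwise we use (A) and let $m$ be twice the order of $g$.

\emph{We may assume $m\ge5$.} If $g^2=1$, replace $y$ by $yxy^{-1}$. Then $t=y^{-1}$, and $n\ge5$ by non-solvability. If $m=3$, then $xyx=yxy$ and $(xy^2)^2=1$. Replace $y$ by $y^2xy^{-2}$. Then $t=y^{-2}$ has order at least $4$, as $n\ge5$ and $n\ne6$; if the order is $4$, apply the first move. Each new pair generates a subgroup reached by steps of index at most $3$. This subgroup is non-solvable, so it is $\Gamma$.

\emph{Means.} The parameter $z$ runs through a coset of $\mu_r$, where $r=\operatorname{lcm}(2,m)$. Write $(h^\pm-h^0)/\dim\chi$ as $T\pm S$ in case (B), and as $2(T\pm S)$ in case (A). Definiteness gives $T\le|S|$. With $s(u)=\frac12(a(u)-a(u^{-1}))$, we have respectively
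\[
S=s(z\chi(y))+s(\eta\chi(t)^{-1}),\qquad S=s(z\chi(y))+\tfrac12s(\eta\chi(g)^{-1}).
\]
Let $e$ be the angle of $\eta^m$ in case (B), and of $\eta^{m/2}$ in case (A). Let $e'$ be the angle of $z^n$. Put $(\!(e)\!)=e-\frac12$ for $e\neq0$, and $(\!(0)\!)=0$. Averaging over $\chi$ with the Plancherel measure of $\Gamma$ gives
\[
\E T=\frac14-\frac{\delta_{e,0}}{2m}-\frac{\delta_{e',0}}{2n},\qquad\E S=\frac{(\!(e)\!)}m+\frac{(\!(e')\!)}n.
\]
Since $\E T>0$, we get
\begin{equation}\label{var}
\mathsf L:=(\E T)^2-(\E S)^2\le\Var S.
\end{equation}

\emph{Variances.} Let $u$ have order $d$, and suppose that each non-trivial subgroup of $\la u\ra$ has at least $N$ conjugates. For $f\in\Bbbk\la u\ra$ without constant term, the orthogonality relations and Cauchy--Schwarz bound the mean square of the normalized trace of $\chi(f)$ by $\|f\|^2/N$. So, for a root of unity $\zeta$,
\[
\Var s(\zeta\chi(u))\le\frac1{12N},\qquad\text{and}\qquad\Var s(\zeta\chi(u))\le\frac{(d-1)(d-2)}{12Nd^2}\ \text{ if }\zeta^d=1.
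\]

The group $\Gamma$ acts faithfully on the conjugates of a non-trivial cyclic subgroup, and a point stabilizer has a non-trivial cyclic normal subgroup. By the list of transitive groups of degree at most $11$, we may take $N=12$ unless the socle is $A_5$ or $PSL_2(7)$. For $PSL_2(7)$ only the elements of order $7$ are exceptional. For these the character table gives a variance of at most $1/147<1/144$, which suffices below.

\emph{Assume that the socle is not $A_5$}, so that $\Var S\le1/36$. Choose $z$ with $e'$ as close to $\frac12$ as possible. Then either $e'\ne0$ and $|(\!(e')\!)|/n\le1/(2\operatorname{lcm}(r,n))$, or $e'=0$ and $r\mid n$.

(i) If $e,e'\ne0$, then $\mathsf L>\frac1{16}-(\frac1{2m}+\frac1{2r})^2\ge\frac5{144}$, contradicting \eqref{var}.

(ii) If $e\ne0=e'$, then $n\ge2m$. So $\mathsf L>(\frac14-\frac1{4m})^2-\frac1{4m^2}\ge0.03$, again a contradiction.

(iii) If $e=0\ne e'$, then either $e'=\frac12$, or $n$ is even and $\operatorname{lcm}(r,n)\ge3n$. Hence $\mathsf L\ge(\frac14-\frac1{2m})^2-\frac1{576}$. This exceeds $0.0207$, $0.026$, $0.030$ for $m=5$, $m=6$, $m\ge7$. In these cases $\Var S$ is less than $0.020$, $0.022$, $0.028$.

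(iv) If $e=e'=0$, take $\eta=z=1$. Then $T^2=S^2$ for $\chi\ne1$, so $\E(T^2-S^2)\le1/|\Gamma|$. As $n\ge6$ is even, $|\Gamma|\ge336$.

For $u$ of order $d$, $a(\chi(u))$ is a constant plus the normalized trace of
\[
f_u=\sum_{0<j<d}\frac{-1+i\cot(\pi j/d)}{2d}\,u^j.
\]
Let $v$ have order $d'$. The covariance of $a(\chi(u))$ and $a(\chi(v)^{-1})$ is the mean over $b\in\Gamma$ of $\sum_wf_u(w)f_{v^b}(w)$. Let $k=|\la u\ra\cap\la v^b\ra|$ and $\phi(k)=\max(0,(k-1)(k-5))$. Since $\sum_{0<j<k}\cot^2(\pi j/k)=(k-1)(k-2)/3$, the real part of this sum is at least $-\phi(k)/(12dd')$.

Any integer greater than $1$ divides $k$ with probability at most $1/12$. Also $\sum_{k\mid l,\,k<l}\phi(k)\le\phi(l)$, because $\phi(k)/k^2$ is non-decreasing. So the mean of $\phi(k)$ is at most $\phi(\gcd(d,d'))/12$. With $\delta=\frac12-\frac1m-\frac1n$, we obtain in both cases (A) and (B)
\[
\E(T^2-S^2)\ge\frac{\delta^2}4-\frac1{144}\Big(\frac{\phi(m)}{m^2}+\frac{2\phi(m)}{mn}+\frac{\phi(n)}{n^2}\Big).
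\]
The right side is $1/324$ for $(m,n)=(6,6)$, and $11/1600$ for $(5,10)$. Otherwise $\delta\ge\frac14$ and the bracket is at most $(\frac12+3\delta)^2$, so the right side exceeds $0.004$. All these values exceed $1/336$.

\emph{Finally let $\Gamma$ be $A_5$ or $S_5$.} If $e=0$, take $\eta=1$ and $z=-1$. All $\chi$ are real, so $S=0$, whereas $\E T>0$.

If $e\ne0$, we are in case (i). The variance of $s(\zeta\chi(u))$ is at most $1/100$ for $u$ of order $5$, by the character table. For other $u$ it is at most $1/120$, since $N\ge10$. If $m=5$, then $\mathsf L>1/25\ge\Var S$. If $m=6$ in case (B), then $\Gamma=S_5$, so $n\ne5$ and $\Var S\le1/30<5/144$. In case (A), $\Var S\le0.15^2<5/144$.
\end{proof}

\begin{lemma}\label{U42}
A transvection of $\Gamma=PSp_4(3)\simeq PSU_4(2)$ is not admissible.
\end{lemma}
\begin{proof}
Take conjugate transvections $x,y$ generating the group $K=SL_2(3)$ of a hyperbolic plane. Its centralizer $C$ is the group $SL_2(3)$ of the orthogonal plane, and $|KC|=288$. Let $l$ be a linear character of $K$ of order $3$, and $\psi$ the irreducible representation of $C$ of degree $3$.

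The Steinberg representation $\chi$ of degree $64$ has trace $0$ on elements of even order, and trace $-8$ on $x^{\pm1}$. So it contains each of $l\ot\psi$ and $l^{-1}\ot\psi$ with multiplicity $(192+96)/288=1$.

Suppose that $x,y$ lift to $\supp V$, with $V$ simple. By Lemma \ref{small}, we may use \eqref{embed} with $m_0=3$, $\eta=1$, $z=-1$, and $t\in K$ of order $3$. Let $v$ run through $V_x\ot V_y$ and $u$ through $l^{\pm1}\ot\psi$. We get two subspaces of $W$, on which $(\sigma,\tau)$ acts by the scalars $(l(y)^{\mp1},-l(y)^{\pm1})$.

An element $b\in G$ moving $(x,y)$ to $\sigma^j(x,y)$ has image $t^jb'$ with $b'\in C$. It acts on these subspaces by $(v,u)\mapsto(\sigma^{-j}bv,b'u)$. So the two subspaces induce isomorphic objects of $\cY$. Hence some $W_{\lambda\mu}$ contains two complex conjugate local systems, each with $\dim H^1_{\rm par}=1$. It is not definite.
\end{proof}

\subsection{Triples}
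Let $x,y$ belong to an admissible class of a centerless group $\Gamma=\la x,y,h\ra$, and put $g=xyh$. The move $\sigma$ acts on $(x,y)$ as before, and $\tau$ conjugates $(y,h)$ by $yh$. Let $\Omega$ be the orbit of $(x,y,h)$ under these moves, modulo conjugation. A \emph{$\sigma$-cusp of width $k$} is a $k$-cycle of $\sigma$ on $\Omega$ such that $\sigma^k$ fixes the triples themselves. We define $\tau$-cusps in the same way.

\begin{lemma}\label{cusps}
There are unitary operators $C_i$ for the $\sigma$-cusps, and $A_j$ for the $\tau$-cusps, of widths $k_j$, with the following property. If $z^2=\varphi(g)$ for a linear character $\varphi$ of $C_\Gamma(g)$, then for at least one choice of sign
\begin{equation}\label{ineq}
\sum_ia(C_i^{\pm1})+\sum_ja\big((z^{k_j}A_j)^{\pm1}\big)\le1.
\end{equation}
\end{lemma}
\begin{proof}
Take $V$ simple, and $\lambda$ supported on the class of a lift of $h$. The points $o\in\Omega$ index summands $W_o$ of $W$, which are permuted by $\sigma$ and $\tau$. Choose $\mu$ occurring in them. Twist $\lambda$ and $\mu$ by a character so that $(\sigma\tau)^2=1$.

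Then $\bigoplus_o\Hom(\mu,W_o)$ is the direct image of a local system on the cover of $\mathbb P^1$ defined by $\Omega$. Let $C_i,A_j$ be its monodromies at the cusps.

Now multiply the centralizer representation of $\mu$ by $\varphi^{\pm1}$. The triples in $o$ with product $g$ form a torsor under $C_\Gamma(g)$. So the monodromies at the cusps are unchanged, while $(\sigma\tau)^2$ is multiplied by $z^{-2}$ for the appropriate sign. A further twist of $\lambda$ and $\mu$ multiplies $\tau$ by $z$. Apply Theorem \ref{hodge} and \eqref{CW}.
\end{proof}

We need two orbits in $S_5$, with $x,y$ transpositions. They are found by listing how $y$ and then $x$ cut or join the cycles of $h$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c}
h,g&|\Omega|&\sigma\text{-widths}&\tau\text{-widths}&z\\\hline
5\text{-cycles}&10&1,1,2,3,3&4,6&\mu_{10}\\
4\text{-cycles}&8&1,2,2,3&5,3&\mu_8
\end{array}
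\end{equation}

\begin{lemma}\label{bad}
The following elements are not admissible:
\begin{enumerate}
\item a reflection in the dihedral group of order $2k$, for $k\ge5$ odd;
\item $i\in P\rtimes\la i\ra$, where $P$ is a quotient of $\Z[i]$ of odd order greater than $5$;
\item an element over a transposition in $U\rtimes S_5$, where $U\subset\F_p^5$ is the sum-zero module and $p\in\{2,3\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that, for an allowed $z$, several $\tau$-cusps have $z^{k_j}=-1$. For any signs, $a(A_j^{\pm1})+a((-A_j)^{\pm1})\ge\frac12$. By \eqref{ineq} there are at most four such cusps.

If there are four, equality holds. Then the angles of all the $A_j$, or of all the $-A_j$, lie in $[0,\frac12]$ with overall mean $\frac14$. This cannot hold for the $iA_j$ as well. So there cannot be four cusps with $z^{k_j}=i$.

(1) Take three reflections, indexed by $\Z/k$. The moves act on their two differences through all of $SL_2(\Z/k)$. So $\Omega$ is the set of primitive vectors modulo $\pm1$. For $k\ge7$ it has at least six $\tau$-cusps of odd width. For $k=5$ the widths are $1,1,5,5$, and $z=i$ is allowed.

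(2) Take three conjugates of $i$. Modulo conjugation they correspond to $P^2/\mu_4$. Here $\sigma(u,v)=(-iu,u+v)$, $\tau^2=1$, and $(\sigma\tau)^2$ is the scalar $-i$. So the moves act through a dihedral group of order $8$.

Its involutions $\sigma\tau$ and $\tau\sigma$ fix no non-zero class. The other three fix only vectors in six submodules of order $|P|$. Since $6(|P|-1)+1<|P|^2$, there is a free orbit. It has four $\tau$-cusps of width $2$. In the group generated by the triple, $g$ is self-centralizing of order $4$, so $z^2=i$ is allowed.

(3) Let $h$ be a $5$-cycle, and let $y$ lie in the given class. The $U$-conjugates of $y$ form an affine line over $\F_p$. If $yh$ has cycle type $(4,1)$, then $y\mapsto(yh)^4$ maps this line bijectively onto $C_U(yh)$. So $yh$ has order $4$ at one point and $4p$ at the others. For type $(3,2)$ the orders are likewise $6$ and $6p$.

The triples $(x,y,h)$ with $x,y$ on one line of the first type form an affine plane. Modulo conjugation, $\sigma$ and $\tau^4$ act on it as transvections with different axes. So all its points but one lie in a single orbit $\Omega$.

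The moves take such planes to planes, and by \eqref{table} they reach type $(3,2)$. Hence $\Omega$ has $\tau$-cusps of widths $4,4p,6,6p$. These are the four non-zero residues modulo $5$.

For $z\in\mu_5$, let $\epsilon(z)$ be a sign for which \eqref{ineq} holds. For $|b|=1$, the sum $\sum_za((zb)^{\epsilon(z)})$ is at least $6/5$. It is at least $7/5$ unless $\epsilon$ cuts $\mu_5$ into arcs of two and three points. This exception cannot occur for both $\epsilon(z)$ and $\epsilon(z^2)$. Summing \eqref{ineq} over $z$ gives $26/5\le5$.
\end{proof}

\begin{lemma}\label{B3}
Let $K\to S_3$ be an epimorphism, and $U\ne1$ an abelian normal subgroup contained in its kernel. Suppose that the elements over $3$-cycles act on $U$ without non-trivial fixed points. Let $\{w,y\}$ be admissible, with $w$ in the kernel and $y$ over a transposition. Then $w$ commutes with $y$.
\end{lemma}
\begin{proof}
Suppose not, and let $x$ be a conjugate of $y$ over another transposition. Lift the three elements, with $x,y\in\supp V$ and $w\in\supp\lambda$.

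In the expansion of $(1-\tau)(1+\sigma\tau)(1-\sigma)$, only the term $1$ fixes the triple $(x,y,w)$. Indeed, the terms containing $\sigma$ move its image in $S_3$, and $\tau$ moves $(y,w)$. So $b=xyw$ is admissible by Lemma \ref{ray}.

Let $b'$ be a conjugate of $b$ over the inverse $3$-cycle. After conjugating $b'$ by $U$, we may assume that $b^2$ and $b'^2$ do not commute. This contradicts Lemma \ref{nonconj}.
\end{proof}

\section{Nichols algebras over non-solvable groups}\label{s5}

\subsection{Composition factors}
We use the following theorems on an almost simple group with socle $S$.
\begin{itemize}
\item Every non-trivial element generates, with some element of $S$, a subgroup containing $S$ \cite{GK}.
\item An element of prime order at least $5$, or of order $6$ or $9$, generates a non-solvable group with one of its conjugates \cite{G1,G2}.
\item The same holds for elements of order $3$, with these exceptions: long root elements of groups of Lie type over $\F_3$, short root elements of $G_2(3)$, and reflections in $PGU_n(2)$, $n\ge4$ \cite{G1}.
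\item Fischer's classification \cite{Fi} of the groups generated by $3$-transpositions, that is, by a class of involutions whose products have order at most $3$.
\end{itemize}

\begin{prop}\label{3tr}
Let $x$ be admissible in a group with a non-abelian simple subnormal subgroup $S$. Then $x$ normalizes $S$. It acts on $S$ either trivially or as a $3$-transposition of $\Gamma=S\la x\ra\subset\operatorname{Aut}S$.
\end{prop}
\begin{proof}
Suppose that $x$ permutes $r\ge2$ conjugates of $S$ cyclically. For $u$ in their product, $r-1$ coordinates of $x^{-1}x^u$ can be prescribed. If $r\ge3$, or if $x^2$ acts non-trivially on $S$, some $\la x,x^u\ra$ is therefore non-solvable, contrary to Proposition \ref{solv}. Otherwise an element of $S$ of prime order at least $5$ gives a contradiction with Lemma \ref{bad}(1).

So $x$ normalizes $S$. We work in $\Gamma$, with $x\ne1$. By Proposition \ref{solv}, the order of $x$ is $3$ or a power of $2$.

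\emph{Step 1: the order is not $3$.} In the symplectic groups and in $PGU_n(2)$, the exceptional class contains the class of Lemma \ref{U42}. In the other exceptional cases, $x$ is conjugate to $x^{-1}$, and it generates $SL_2(3)$ or $A_4$ with a conjugate $y$. The pair $x,y^{-1}$ then contradicts Lemma \ref{nonconj}.

\emph{Step 2: $x^2=1$.} For a conjugate $y$, put $K=\la x,y\ra$. By Lemma \ref{small}(2), $x^4$ centralizes the chief factors of $K$ of odd order. So $x^4\in O_2(K)$, and $x^4=1$ by the Baer--Suzuki theorem. Assume $x^2\ne1$. We claim that every non-commuting pair has one of three types:
\begin{enumerate}
\item[(I)] $x,y$ are not conjugate in $K$;
\item[(II)] $xyx=yxy$;
\item[(III)] $x,y$ are conjugate in $K\simeq\F_5\rtimes\Z/4$.
\end{enumerate}

If they are conjugate, $K$ maps onto some $\F_q\rtimes\Z/n$ with $q$ odd and $n\in\{2,4\}$. If $n=4$, Lemma \ref{small}(2) makes $K/Z(K)$ a quotient of $\Z[i]\rtimes\la i\ra$, and Lemma \ref{bad}(2) gives (III).

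Otherwise $K$ maps onto $S_3$, by Lemma \ref{bad}(1). Let $K/N$ be the largest central extension of this $S_3$ which is a quotient of $K$. If $N=1$ we have (II). If not, take a chief factor $N/N_1$. If its order is even, $K$ maps onto $S_4$, and Lemma \ref{small}(1) gives (II). If its order is odd, Lemma \ref{bad} leaves two cases. Either the order is $5$, and we are back in the case $n=4$. Or the order is $3$, and $K$ maps onto the dihedral group of order $18$, which is excluded. This proves the claim.

In type (II), $K$ is a quotient of $\la x,y\mid x^4,\ xyx=yxy\ra$, of order $96$. Hence $y^{x^2}$ commutes with $y$, and $x^2$ is central exactly when $y^2$ is. In types (I) and (II), $\la x^2,y^2\ra$ is a $2$-group. By Baer--Suzuki, type (III) occurs.

Let $(x,y)$ have type (III), and let $w\ne x$ be a conjugate commuting with $x$. We claim that $w$ commutes with $y$. Suppose not. Then $w$ does not commute with $y^2$, as $y\in\la x,y^2\ra$. If $(y,w)$ has type (I) or (II), then $y^w$ or $y^{w^2}$ commutes with $y$, differs from it, and has type (III) with $x$. After renaming, we may thus assume that $(w,y)$ has type (III).

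Now $xy$ and $wy$ are involutions. So $xw^{-1}$ is centralized by $x$ and inverted by $y$. As $x,y$ are conjugate in $K$, it is a central involution of $\la K,w\ra$. But then $w$ and $y$ are not conjugate in $\la w,y\ra$. This proves the second claim.

Call \emph{blocks} the connected components of the graph of pairs of type (III). Distinct commuting elements lie in different blocks, and these blocks commute elementwise.

Let $Y$ be the set of five conjugates of $x$ in a group $K$ of type (III), and let $P=O_5(K)$. We show that $P$ fixes the block of every $w$ outside the block of $Y$. This is clear if the squares of two elements of $Y$ commute with $w$. It also holds if two elements $y\in Y$ have type (II) with $w$, because both elements $ywy^{-1}=y^w$ lie in the block of $Y^w$. In the remaining case, $w^2$ centralizes $K$ and $K^w$ commutes with $K$. Then $w$ and a $P$-conjugate of $w$ generate a group mapping onto the dihedral group of order $10$, which is excluded.

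So $P$, and hence $S$, fixes every block. As $S$ is transitive on the class, there is only one block, and no two conjugates of $x$ commute. Then type (I) does not occur, and $x^2=y^2$ in type (II). So $x^2$ commutes with none of its other conjugates, contradicting Glauberman's $Z^*$-theorem.

\emph{Step 3: products have order at most $3$.} They have order at most $4$, by Lemmas \ref{nonconj} and \ref{bad}(1). Write $a\sim b$ if $ab$ has order $3$, and then call $\{a,b,a^b\}$ a \emph{line}. We have:

$(*)$ No element of the class commutes with one point of a line and has a product of order $4$ with another.

Otherwise these elements would generate the Weyl group of type $B_3$ or its quotient $S_4$, contradicting Lemma \ref{B3}.

Suppose that $xw$ has order $4$, and put $x'=x^w$. We claim that $a\sim x$ implies $a\sim x'$. Let $L=\{x,a,b\}$ be the line through $x$ and $a$. By $(*)$, $w$ commutes with no point of $L$.

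If $w\sim a$ and $w\sim b$, then $\la L,w\ra$ is a quotient of $(\Z/4)^2\rtimes S_3$, where the claim holds. If $w\sim a$ and $wb$ has order $4$, then $w^x$ violates $(*)$ on the line through $w$ and $a$. The same applies with $a,b$ exchanged.

Suppose that all three products have order $4$ and that $a\not\sim x'$. Since $x'$ commutes with $x$, $(*)$ shows that it commutes with $L$, and then that $L^w$ commutes with $L$. So $\la L,w\ra=S_3\wr\Z/2$. By Lemma \ref{ray}, $xw$ is admissible, contradicting Lemma \ref{bad}(2) for $P=\F_9$.

Call two elements \emph{twins} if they have the same $\sim$-neighbors. We have shown that $x$ and $x'$ are twins. For any $b$ in the class, $b^x$ and $b^{x'}$ are twins too. Indeed, if $b\sim x$ they equal $x^b$ and $x'^b$, and otherwise both are twins of $b$. So $xx'\ne1$, and hence $S$, fixes every class of twins. Then all conjugates are twins and there are no lines, contradicting Baer--Suzuki.
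\end{proof}

\subsection{Extensions of the transpositions}

\begin{prop}\label{fibers}
Let $X$ be an admissible class generating $G$, and let $G\to S_5$ map $X$ onto the transpositions. Then $|X|=10$.
\end{prop}
\begin{proof}
Suppose not. Passing to a quotient, we may assume that the kernel contains a minimal normal subgroup $U$ such that $X$ has $10$ elements modulo $U$. Then $G/U$ is a central extension of $S_5$, with commutator subgroup $A_5$ and with center generated by the common square of these $10$ elements.

If $U$ is central, take $x,y$ over $(12),(23)$. The class of $x$ in $\la x,y,U\ra$ has three elements. So some pair $x,yu$ with $u\in U$ contradicts Lemma \ref{nonconj}.

Thus $x$ acts non-trivially on $U$. Let $x,y$ now lie over $(12),(34)$. Lemma \ref{nonconj} applies to $x,y^u$ for all $u\in U$.

If $U$ is non-abelian, it is simple by Proposition \ref{3tr}. Since $\operatorname{Out}U$ is solvable, $C_G(U)$ covers $A_5$, so we may choose $y$ acting on $U$ as $x$ does. By Proposition \ref{3tr} and Baer--Suzuki, some $x,y^u$ generate $S_3$ modulo $C_G(U)$. This contradicts Lemma \ref{nonconj}.

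So $U$ is a simple $\F_p[G/U]$-module. As $x^2$ commutes with every $(y^u)^2$, we get $(x^2-1)^2=0$ on $U$. Hence $x^2=1$ on $U$ by Schur's lemma, and $U$ is an $S_5$-module. Lemma \ref{bad}(1) gives $p\le3$.

We claim that $(x-1)(y-1)=0$ on $U$. For $p=3$, $x$ commutes with every $(xy^u)^2$. This gives $(x-1)(1+xy)(y-1)=0$, and the claim follows. For $p=2$, the only simple module violating it is the natural module of $SL_2(4)$. There $3$-cycles have no fixed vectors, and Lemma \ref{B3}, applied to the preimage of $\la(12)\ra\times S_{\{3,4,5\}}$, excludes it.

The only non-trivial simple module satisfying the claim is the sum-zero module in $\F_p^5$. For it $H^2(G/U,U)=0$. Indeed, for $p=2$ it is projective over $A_5$. For $p=3$ it is a summand of the permutation module, and odd permutations act by $-1$ on $H^1(A_4,\F_3)$ and $H^2(A_4,\F_3)$. So $G$ maps onto $U\rtimes S_5$, contradicting Lemma \ref{bad}(3).
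\end{proof}

\subsection{Trivializing the associator}

\begin{prop}\label{untwist}
Let $\dim\cB(V)<\infty$. Suppose that $X=\supp V$ generates $G$ and is isomorphic, as a rack, to the transpositions of $S_n$, with $n\in\{5,6\}$. Then condition (2) of Theorem \ref{main} holds.
\end{prop}
\begin{proof}
The group $G$ is a quotient of the enveloping group $G_X=A_n\rtimes\la x\ra$ by a subgroup of its center $\la x^2\ra$.

Restrict $V$ to the group generated by two non-commuting elements of $X$. There the centralizer of $x$ is cyclic, and $V$ is simple by Lemma \ref{nonconj}. So $\dim V_x=1$. Let $\epsilon_k$ be the scalar by which $\sigma^k$ acts on $V_x\ot V_y$ when $(x,y)$ has period $k\in\{1,2,3\}$.

For the orbits \eqref{table}, the centralizers in $G$ of lifts of $h$ and $g$ are abelian with two generators. By \cite[Theorem 3.2]{AG}, the projective representations defining $\lambda$ and $\mu$ have degree one. So the operators of Lemma \ref{cusps} are scalars, and $C_i=\epsilon_k$ at a $\sigma$-cusp of width $k$.

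Each $\epsilon_k$ occurs twice in one of the two rows. Suppose $\epsilon_k\ne1$. After a Galois conjugation its angle lies in $[\frac16,\frac12]$. Then \eqref{ineq} confines $z^{k_1}A_1$ to an arc of length $\frac23$. But this scalar runs through a coset of $\mu_5$ or $\mu_8$. Hence $\epsilon_1=\epsilon_2=\epsilon_3=1$.

Let $E\subset H^3(G_X,\Bbbk^\times)$ be the group of classes admitting a module supported on $X$ with one-dimensional components. The pair $I=(\epsilon_2\epsilon_1^{-2},\epsilon_3\epsilon_1^{-3})$ is multiplicative, and it is trivial for untwisted modules. So it is a homomorphism on $E$. We show that it is injective.

The groups $H^2(A_n,\Bbbk^\times)$ and $H^3(A_n,\Bbbk^\times)$ are cyclic, of orders $2$ and $30$ for $n=5$, and $6$ and $60$ for $n=6$. Odd permutations invert the $5$-part of $H^3$ and the $3$-part of $H^2$. By the Wang sequence, $|H^3(G_X,\Bbbk^\times)|$ is at most $12$ for $n=5$, and at most $24$ for $n=6$.

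For $n=6$, the non-trivial class coming from $H^2(A_6,\Bbbk^\times)$ is not in $E$. Its transgression at $x$ is non-trivial on the four-group in $A_{\{3,4,5,6\}}$. So $|E|\le12$ in both cases.

The second Chern class of the permutation representation lies in $E$. Indeed, by the Whitney formula its restriction to $S_2\times S_{n-2}$ is a sum of classes inflated from $(\Z/2)^2$ and from $S_{n-2}$. It is non-trivial on $\la(12)(34)\ra$ and on $\la(123)\ra$.

For this class and commuting $x\ne y$, the twist on $V_x\ot V_y^*$ is therefore $\pm i$, and it equals $\epsilon_1^2/\epsilon_2$. For non-commuting $x,y$, the cube of the twist on $V_x\ot V_y$ is $\epsilon_3^2\epsilon_1^6$ and has order $3$, while $\epsilon_1^4=1$ for a module over $S_n$. Thus the image of $I$ has an element of order $12$, and $I$ is injective.

So $\omega$ is trivial on $G_X$, hence on some finite quotient $G_X/\la x^{2N}\ra$. There $\epsilon_1=1$ says that $x$ acts on $V_x$ by $-1$.
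\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\dim\cB(V)<\infty$. By Proposition \ref{3tr}, a non-abelian chief factor of $G$ is a simple group $S$, and $G$ maps onto a group $S\la x\ra$ generated by $3$-transpositions. By \cite{Fi}, this is a symmetric group, a symplectic or unitary group over $\F_2$, an orthogonal group over $\F_2$ or $\F_3$, or a Fischer group. Each of these, except $S_5$, contains $S_6$ generated by elements of the class.

Suppose that the transpositions of $S_6$ are admissible, and lift them to the support of a module with finite-dimensional Nichols algebra. By Lemma \ref{nonconj}, the elements over the transpositions of $S_5$ form a single class of the group they generate. By Proposition \ref{fibers}, each transposition has only one lift. Proposition \ref{untwist} then gives an ordinary Yetter--Drinfeld module over a finite group, with finite-dimensional Nichols algebra, whose support is the rack of transpositions of $S_6$. By \cite[Theorem 1.1]{A+}, there is no such module.

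So $G$ maps onto $S_5$, with $X$ going to the transpositions. Propositions \ref{fibers} and \ref{untwist} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The elements in question form the support $X$ of a module with finite-dimensional Nichols algebra. Suppose that $\la X\ra$ is non-solvable. Let $K$ be minimal among the non-solvable subnormal subgroups generated by elements of $X$. Each $K$-class in $X\cap K$ generates a normal subgroup of $K$, and one of these is non-solvable. So one class generates $K$, and Theorem \ref{main} applies.

If $G$ is non-abelian simple, it follows that $X\subset\{1\}$. Since $\Ext^1(\1,\1)=0$, the category $\cC$ is semisimple.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAH} N. Andruskiewitsch, I. Angiono, I. Heckenberger, \emph{On finite GK-dimensional Nichols algebras of diagonal type}, Contemp. Math. 728 (2019).
\bibitem{A+} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.
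\bibitem{AHV} N. Andruskiewitsch, I. Heckenberger, L. Vendramin, \emph{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.
\bibitem{AG} I. Angiono, C. Galindo, \emph{Pointed finite tensor categories over abelian groups}, Internat. J. Math. 28 (2017).
\bibitem{AP} A. Ardizzoni, A. Pavarin, \emph{Bosonization for dual quasi-bialgebras and preantipode}, J. Algebra 390 (2013).
\bibitem{Dr} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$}, Leningrad Math. J. 2 (1991).
\bibitem{ETW} J. Ellenberg, T. Tran, C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, AMS, 2015.
\bibitem{Fi} B. Fischer, \emph{Finite groups generated by $3$-transpositions I}, Invent. Math. 13 (1971); M. Aschbacher, \emph{$3$-transposition groups}, Cambridge, 1997.
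\bibitem{G1} S. Guest, \emph{A solvable version of the Baer--Suzuki theorem}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{G2} S. Guest, \emph{Further solvable analogues of the Baer--Suzuki theorem and generation of nonsolvable groups}, arXiv preprint (2010).
\bibitem{GK} R. Guralnick, W. Kantor, \emph{Probabilistic generation of finite simple groups}, J. Algebra 234 (2000).
\bibitem{HS} I. Heckenberger, H.-J. Schneider, \emph{Hopf algebras and root systems}, AMS, 2020.
\bibitem{HV} I. Heckenberger, L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, arXiv:1311.2881; \emph{A classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, arXiv:1412.0857.
\bibitem{HLYY} H.-L. Huang, G. Liu, Y. Yang, Y. Ye, \emph{On the classification of finite quasi-quantum groups over abelian groups}, arXiv:2403.04455.
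\bibitem{Ih} Y. Ihara, \emph{On the embedding of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ into $\widehat{GT}$}, LMS Lecture Note Ser. 200 (1994).
\bibitem{Is} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.
\bibitem{KS} M. Kapranov, V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, arXiv:1904.09325.
\bibitem{KL} T. Kerler, V. Lyubashenko, \emph{Non-semisimple topological quantum field theories for $3$-manifolds with corners}, Lecture Notes in Math. 1765 (2001).
\bibitem{Li} B. Li, \emph{Classification of finite-dimensional Nichols algebras of rank two in twisted Yetter--Drinfeld categories}, arXiv:2609.09812.
\bibitem{Sc} L. Scott, \emph{Matrices and cohomology}, Ann. of Math. 105 (1977).
\bibitem{Se} P. \v Severa, \emph{Quantization of Lie bialgebras revisited}, arXiv:1401.6164.
\bibitem{Sh1} K. Shimizu, \emph{Non-degeneracy conditions for braided finite tensor categories}, Adv. Math. 355 (2019).
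\bibitem{Sh2} K. Shimizu, \emph{Further results on the structure of (co)ends in finite abelian categories}, Appl. Categ. Structures 28 (2020).
\bibitem{Ta} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields, Springer, 1967; G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988).
\end{thebibliography}
\end{document}
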